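\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbf A}
\newcommand{\bP}{\mathbf P}
\newcommand{\bI}{\mathbf I}
\newcommand{\bw}{\mathbf w}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cK}{\mathcal K}
\newcommand{\sI}{\mathscr I}
\newcommand{\bal}{\boldsymbol\alpha}
\newcommand{\bga}{\boldsymbol\gamma}
\newcommand{\bDe}{\boldsymbol\Delta}
\newcommand{\hf}{\tfrac12}
\DeclareMathOperator{\PGL}{PGL}
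\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\title[Cup products and triple product $L$-functions]{Cup products and triple product $L$-functions over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that central values of balanced triple product $L$-functions for $\PGL_2$ over an arbitrary number field are algebraic and Galois equivariant, in the automorphic form of Deligne's conjecture. We also construct $p$-adic $L$-functions interpolating their square roots in nearly ordinary families. Both results come from an exact formula relating the central value to the square of a cup product on an arithmetic quotient of a product of hyperbolic $3$-spaces. The main new ingredient is the evaluation of Ichino's local integral at a complex place in every balanced weight. As applications, we obtain a rationality theorem for triples of elliptic curves over imaginary quadratic fields and a criterion for the non-vanishing of cup products on arithmetic hyperbolic $3$-manifolds.
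\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a number field. Our goal is to prove the algebraicity of the central values of balanced triple product $L$-functions for $\PGL_2$ over $F$, and to interpolate their square roots $p$-adically. The existing general results of this kind use holomorphic modular forms or definite quaternion algebras, so they require $F$ to be totally real. To our knowledge the problem has been open even for three elliptic curves over an imaginary quadratic field. We solve it by showing that, up to explicit factors, the central value is the square of the cup product of three cohomology classes of lowest degree. The statements need some preparation on weights, periods and Euler factors.

\subsection{Triple product $L$-functions}
Let $\Sigma$ be the set of embeddings $F\hookrightarrow\C$. Let $r_1$ and $r$ be the numbers of real and complex places. We say that a cuspidal automorphic representation $\pi$ of $\PGL_2(\A_F)$ has \emph{weight} $k=(k_\tau)\in\Z_{\ge0}^\Sigma$ if
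\begin{itemize}
\item at a real place $\tau$ it is the discrete series of lowest weight $2k_\tau+2$;
\item at a complex place $\{\tau,\bar\tau\}$ we have $k_\tau=k_{\bar\tau}$, and it is induced from the characters $(z/\bar z)^{\pm(k_\tau+1/2)}$.
\end{itemize}
These are the cohomological cuspidal representations, and elliptic curves correspond to $k=0$. For $\sigma\in\Aut(\C)$ there is a conjugate cuspidal representation ${}^\sigma\pi$, whose weight is a permutation of $k$ \cite{Clo}.

Let $\Pi=\pi_1\times\pi_2\times\pi_3$, where $\pi_i$ has weight $k_i$. Throughout the paper $(i,j,l)$ denotes a cyclic permutation of $(1,2,3)$. Put
\begin{equation}\label{E:a}
a_0=k_1+k_2+k_3+1,\qquad a_l=k_i+k_j-k_l .
\end{equation}
We call $\Pi$ \emph{balanced} if $a_{l,\tau}\ge0$ for all $l$ and $\tau$. The completed central value is then
\[
\Lambda(\hf,\Pi)=L(\hf,\Pi)\prod_{\tau\in\Sigma}\prod_{l=0}^3\Gamma_\C(a_{l,\tau}+1),\qquad \Gamma_\C(s)=2(2\pi)^{-s}\Gamma(s).
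\]

\subsection{Periods}
Over $\Q$, Blasius \cite{Bla} showed that Deligne's period of a balanced triple product is the product of the periods $c^+c^-$ of its three factors. When $F$ has a complex place, no motive is known to be attached to a general $\pi$. Deligne's conjecture \cite{Del} is then formulated by expressing $c^+c^-$ through critical values of $\pi$ itself.

Call a pair $(\xi,\xi')$ of finite order Hecke characters of $F$ \emph{admissible} for $\pi$ if
\begin{itemize}
\item $\vartheta=\xi\xi'$ satisfies $\vartheta^2=1$ and is odd at every real place;
\item $\xi^2=1$ in case $F$ has a real place;
\item $L(\hf,\pi\otimes\xi)L(\hf,\pi\otimes\xi')\ne0$.
\end{itemize}
Let $N_\vartheta$ be the norm of the conductor of $\vartheta$, and put
\[
c(\pi;\xi,\xi')=N_\vartheta^{1/2}\,\Lambda(\hf,\pi\otimes\xi)\,\Lambda(\hf,\pi\otimes\xi').
\]
By Hida's theorem \cite[Theorem I]{Hida}, this is an algebraic multiple of the product of two modular symbol periods of $\pi$ of opposite signatures.

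\subsection{The modified Euler factor at $p$}
Let $v$ be a finite or complex place, and let $\chi=(\chi_1,\chi_2,\chi_3)$ be a triple of characters of $F_v^\times$. Put
\begin{equation}\label{E:gamma}
\eta_0=\chi_1\chi_2\chi_3,\qquad \eta_l=\chi_i\chi_j\chi_l^{-1},\qquad
\bga(\chi)=\prod_{l=0}^3\gamma(s,\eta_l,\psi_v)\Big|_{s=1/2}.
\end{equation}
Suppose that $v$ divides a prime $p$ and that $\pi_{i,v}$ is a quotient of the representation induced from $(\chi_i,\chi_i^{-1})$. We set
\[
\mathcal E_v(\Pi)=\bga(\chi)/L(\hf,\Pi_v).
\]
The $\chi_i^{-1}$ will be the ordinary characters, so the $\eta_l^{-1}$ are the four characters of the balanced filtration. Since $\bga(\chi)^{-1}=\prod_l\gamma(\hf,\eta_l^{-1},\psi_v)$, this is the factor prescribed by Coates and Perrin-Riou \cite{CPR}.

\subsection{The main results}
The first theorem concerns a single triple. There is no restriction on $F$ or on the conductors.

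\begin{thmA}\label{T:A}
Let $\Pi$ be balanced and let $\sigma\in\Aut(\C)$.
\begin{enumerate}
\item $L(\hf,\Pi)=0$ if and only if $L(\hf,{}^\sigma\Pi)=0$.
\item If $L(\hf,\Pi)\neq0$, then each $\pi_i$ has an admissible pair $(\xi_i,\xi_i')$, and for every choice of such pairs
\[
\sigma\left(\frac{\Lambda(\hf,\Pi)}{\prod_{i=1}^3c(\pi_i;\xi_i,\xi_i')}\right)
=\frac{\Lambda(\hf,{}^\sigma\Pi)}{\prod_{i=1}^3c({}^\sigma\pi_i;{}^\sigma\xi_i,{}^\sigma\xi_i')}.
\]
In particular the quotient is an algebraic number.
\end{enumerate}
\end{thmA}

Over $\Q$ and totally real fields, this subject was developed by Garrett \cite{Gar}, Harris and Kudla \cite{HK91}, Gross and Kudla \cite{GK}, Garrett and Harris \cite{GH}, B\"ocherer and Schulze-Pillot \cite{BSP}, and Chen and Cheng \cite{CC}. Over arbitrary number fields, Hida \cite{Hida} treated $\GL_2$ and $\GL_2\times\GL_2$. Raghuram \cite{Rag} and Li, Liu and Sun \cite{LLS} treated $\GL_n\times\GL_{n-1}$, which applies to a triple product when two of its factors agree. Ratios of consecutive critical values of certain triple products are studied in \cite{CCDR}, but for elliptic curves the centre is the only critical point. The work closest to ours in method is Molina's cohomological form of Waldspurger's formula \cite{Mol}, and its application to periods by Guitart and Molina \cite{GM}.

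For the second theorem, let $p$ be any prime. Let $D$ be a quaternion algebra over $F$ which is ramified at all real places and split above $p$. Put
\begin{equation}\label{E:CD}
C_D=2^{-3-4r_1-2r}\,|d_F|^{-3}\prod_{v\mid \operatorname{disc}D}(q_v-1)^{-2}.
\end{equation}
Nearly ordinary families on $D^\times/F^\times$ are defined in \S\ref{SS:fam}. A classical point $Q$ of a family determines a cuspidal representation $\pi_Q$ and a period $\Omega_Q$.

\begin{thmA}\label{T:B}
Let $\bal_1,\bal_2,\bal_3$ be nearly ordinary families on $D^\times/F^\times$ with coefficient rings $\bI_1,\bI_2,\bI_3$, and let $\mathcal R=\bI_1\widehat\otimes\bI_2\widehat\otimes\bI_3$. There is an element $\Theta\in\mathcal R[1/p]$ with the following property. If $Q=(Q_1,Q_2,Q_3)$ is a triple of classical points and $\Pi_Q=\pi_{Q_1}\times\pi_{Q_2}\times\pi_{Q_3}$ is balanced, then
\[
\Theta(Q)^2=C_D\cdot\frac{\Lambda(\hf,\Pi_Q)}{\Omega_{Q_1}\Omega_{Q_2}\Omega_{Q_3}}\cdot\prod_{v\mid p}\mathcal E_v(\Pi_Q)\cdot\sI^p(Q).
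\]
Here $\sI^p(Q)$ is the product of the normalized local integrals \eqref{E:Iv} over the finite places $v\nmid p$.
\end{thmA}

For $F=\Q$, balanced $p$-adic triple product $L$-functions were constructed by Greenberg and Seveso \cite{GS} and by Hsieh \cite{Hsi}. Hsieh's formula is also explicit at the ramified primes. We leave the factors there as local integrals, which Lemma~\ref{L:rat} shows to be Galois equivariant. For new vectors in three Steinberg representations they are computed in \cite[\S7]{II}.

\begin{rem}
We treat only trivial central characters and balanced weights, and our periods are automorphic. When $\pi$ comes from an elliptic curve, the comparison of $c(\pi;\xi,\xi')$ with the N\'eron periods is Deligne's conjecture for that curve, which we do not prove.
\end{rem}

\subsection{Outline of the proofs}
The manifold attached to $D^\times/F^\times$ has dimension $3r$, and cusp forms first appear in its cohomology in degree $r$. Three such classes can therefore be multiplied and integrated. The result is algebraic if the classes are, and Ichino's formula \cite{Ich} relates its square to $L(\hf,\Pi)$. This says nothing until one knows that the local integrals at the complex places are non-zero. For Galois equivariance and for interpolation one needs their exact values.

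We compute these integrals and those at $p$ from a single identity (Proposition~\ref{P:key}). It says that the local integral is $\bga(\chi)$ times the square of an integral over triples of points of $\bP^1$. At a complex place, Cayley's $\Omega$-process removes the weight and produces the four $\Gamma$-factors. The remaining integral, of weight zero, is evaluated by Cauchy's formula. At a place above $p$ the integral over triples is just a volume.

The trilinear form on $(\bP^1)^3$ is classical (see \cite{BR}). Factorizations of integrals of matrix coefficients were used by Michel and Venkatesh \cite{MV}, Sakellaridis and Venkatesh \cite{SV}, and Hsieh \cite[\S5]{Hsi}. The strategy of combining an open orbit integral with a reduction to trivial coefficients is that of \cite{LLS}. The element $\Theta$ is obtained by integrating the interpolated invariant polynomial of \cite{GS} over triples of distinct residue discs. This is a measure-theoretic form of the regularized diagonal cycle of \cite[\S4.6]{Hsi}.

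In \S\ref{S:2} we fix the local models and the cohomology classes. In \S\ref{S:3} we construct $\Theta$ and apply Ichino's formula. The local integrals are computed in \S\ref{S:4} and \S\ref{S:5}. The main theorems are proved in \S\ref{S:6}, and \S\ref{S:7} contains applications.

\subsection*{Notation}
We write $\A=\A_F$, and $\A_f$, $\A_f^p$ for the finite adeles and those away from $p$. The discriminant of $F$ is $d_F$, and $q_v$ is the order of the residue field at $v$. The symbols $L$ and $\zeta_F$ denote Euler products over the finite places, and $\Lambda$ includes the archimedean factors. We fix an isomorphism $\overline\Q_p\simeq\C$.

For finite $v$, the additive character $\psi_v$ has conductor $\cO_{F_v}$. For complex $v$ we take $\psi_v(z)=e^{2\pi\sqrt{-1}(z+\bar z)}$ and $|z|=z\bar z$. The measure $dz$ on $F_v$ is self-dual, so on $\C$ it is twice the Lebesgue measure $dA$. For a character $\chi$ of $F_v^\times$, define $\re\chi$ by $|\chi|=|\cdot|^{\re\chi}$, and write $\gamma(\chi)=\gamma(\hf,\chi,\psi_v)$. Thus $\gamma(\chi)\gamma(\chi^{-1})=\chi(-1)$.

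\section{Automorphic forms and cohomology classes}\label{S:2}

Let $D$ be a quaternion algebra over $F$ ramified at all real places, and let $G=D^\times/F^\times$. We allow $D=\mathrm M_2(F)$ if $r_1=0$.

\subsection{Measures}
Define $dg=\prod_vdg_v$ on $G(\A)$ as follows. At a finite place, the image of the unit group of a maximal order has volume one. At a real place, $G(F_v)$ has volume one. At a complex place, $dg_v$ is the product of the volume on hyperbolic space $\mathbf H^3$ of curvature $-1$ and the probability measure on $\mathrm{PSU}(2)$. By the volume formula \cite{BorV}, the Tamagawa measure is $c_D\,dg$ with
\begin{equation}\label{E:cD}
c_D=(4\pi^2)^{r_1}(16\pi^2)^{r}\,|d_F|^{-3/2}\zeta_F(2)^{-1}\prod_{v\mid\operatorname{disc}D}(q_v-1)^{-1}.
\end{equation}

\subsection{Algebraic representations}
Let $x=(X,Y)$ be a row vector, and let $x\wedge y$ be the determinant of two such vectors. For $m\ge0$ let $L_m$ be the space of homogeneous polynomials of degree $2m$ over $\C$, with the action $(gP)(x)=\det(g)^{-m}P(xg)$ of $\PGL_2(\C)$. Put $P(\partial)=P(\partial_Y,-\partial_X)$. The map $P\mapsto P(\partial)$ is $\SL_2(\C)$-equivariant, and
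\[
B(P,P')=(2\pi)^{-2m}P(\partial)P'
\]
is an invariant bilinear form on $L_m$. For a balanced triple of integers $k_1,k_2,k_3$, put
\[
\delta=\prod_{l=1}^3 x_i\wedge x_j,\qquad \Delta=\prod_{l=1}^3(x_i\wedge x_j)^{a_l}.
\]
Then $\Delta$ is an invariant vector in $L_{k_1}\otimes L_{k_2}\otimes L_{k_3}$.

\begin{lm}\label{L:Cayley}
For any local branch of $\delta^s$ we have $\Delta(\partial)(\Delta\delta^s)=\beta(s)\delta^s$, where $\beta$ is a polynomial with $\beta(0)=a_0!\,a_1!\,a_2!\,a_3!$.
\end{lm}

\begin{proof}
We have $\Delta(\partial)=\prod_l\square_{ij}^{a_l}$ with $\square_{ij}=\partial_{X_i}\partial_{Y_j}-\partial_{Y_i}\partial_{X_j}$. Let $h=(x_2\wedge x_3)^b(x_3\wedge x_1)^c$. Then $\square_{12}h=0$, and the Leibniz rule and Euler's relation give Cayley's identity
\[
\square_{12}\big((x_1\wedge x_2)^ah\big)=a(a+b+c+1)(x_1\wedge x_2)^{a-1}h .
\]
Applying this identity and its cyclic permutations $a_1+a_2+a_3=a_0-1$ times, we find
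\[
\beta(s)=\prod_{n=2}^{a_0}(3s+n)\cdot\prod_{l=1}^3\prod_{n=1}^{a_l}(s+n).\qedhere
\]
\end{proof}

\subsection{Principal series}\label{SS:ps}
Let $v$ be finite or complex. For a function $h$ on $F_v^2\smallsetminus0$ with $h(tx)=|t|^{-2}h(x)$, put $\int h(x)\,dx=\int_{F_v}h(1,z)\,dz$. This integral is invariant under $\SL_2(F_v)$. We realize the representation of $\PGL_2(F_v)$ induced from $(\chi,\chi^{-1})$ as the space $I(\chi)$ of smooth functions on $F_v^2\smallsetminus0$ with
\[
f(tx)=\chi(t)^{-2}|t|^{-1}f(x),\qquad (gf)(x)=\chi(\det g)|\det g|^{1/2}f(xg).
\]
The pairing $\langle f,f'\rangle=\int ff'\,dx$ between $I(\chi)$ and $I(\chi^{-1})$ is invariant.

Every $f\in I(\chi)$ has the form $f_{\Phi,\chi}(x)=\int_{F_v}\Phi(tx)\chi(t)^2\,dt$ with $\Phi\in C_c^\infty(F_v^2\smallsetminus0)$. Let $\widehat\Phi(x)=\int_{F_v^2}\Phi(y)\psi_v(x\wedge y)\,dy$. The normalized intertwining operator $M\colon I(\chi)\to I(\chi^{-1})$ is characterized for $|\re\chi|<\hf$ by
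\[
Mf_{\Phi,\chi}=f_{\widehat\Phi,\chi^{-1}}
\]
(see \cite[\S14]{Jac}). It is $\gamma(0,\chi^2,\psi_v)$ times the standard intertwining integral, and it is holomorphic for $\re\chi<\hf$. Put
\[
B(f,f')=\langle f,Mf'\rangle\qquad(f,f'\in I(\chi)).
\]
If $v$ is finite and $\chi^2=|\cdot|^{-1}$, we call $\chi$ \emph{special}. In that case $B$ descends to a non-zero form on the twisted Steinberg quotient of $I(\chi)$.

\begin{lm}\label{L:Tate}
Let $\eta\eta'=\chi^2$, with $|\re\eta|<\hf$ and $|\re\eta'|<\hf$. For $f\in I(\chi)$ put
\[
Z(f;\eta,\eta')=\int f(x)\,\eta(X)\eta'(Y)|XY|^{-1/2}\,dx .
\]
Then $Z(Mf;\eta'^{-1},\eta^{-1})=\eta(-1)\gamma(\eta)\gamma(\eta')Z(f;\eta,\eta')$.
\end{lm}

\begin{proof}
A change of variables gives
\[
Z(f_{\Phi,\chi};\eta,\eta')=\iint\Phi(X,Y)\,\eta(X)\eta'(Y)|XY|^{-1/2}\,dX\,dY,
\]
and likewise for $\widehat\Phi$. Apply Tate's functional equation in each variable.
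\end{proof}

\subsection{Cohomology classes}\label{SS:coh}
Let $\pi$ have weight $k$, and suppose that it has a Jacquet--Langlands transfer $\pi^D$ to $G(\A)$. Let $L_k=\bigotimes_\tau L_{k_\tau}$, on which $G(F)$ acts through splittings $D\otimes_\tau\C\simeq\mathrm M_2(\C)$.

If $v$ is real, then $\pi_v^D=L_{k_v}$, and we let $\omega_v$ be the identity map of this space.

If $v$ is complex, put $m=k_v$. Then $\pi_v^D=I(\lambda_m)$ with $\lambda_m(z)=z^{2m+1}|z|^{-m-1/2}$. Its elements satisfy $f(tx)=t^{-2m-2}\,\bar t^{\,2m}f(x)$. A smooth function $u$ on $\bP^1(\C)$ gives an element $u'\in I(\lambda_0)$ with $u'(1,z)=\partial u/\partial z$, and $u\mapsto u'$ is equivariant. Identify $\bP^1(\C)$ with the boundary of the ball model of $\mathbf H^3$ by the coordinates
\[
u_1+\sqrt{-1}\,u_2=\frac{2z}{1+z\bar z},\qquad u_3=\frac{1-z\bar z}{1+z\bar z}.
\]
Let $e_1,e_2,e_3$ be the corresponding orthonormal basis of the tangent space $\mathfrak p_v$ at the centre. Define a $\mathrm{PSU}(2)$-equivariant map $\omega_v\colon\mathfrak p_v\otimes L_m\otimes\overline{L_m}\to I(\lambda_m)$ by
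\begin{equation}\label{E:omega}
\omega_v(e_n\otimes P\otimes\overline{P'})=(2\pi)^{-2m-1}\,\overline{P'}\cdot P(\partial)u_n' .
\end{equation}
It is non-zero by Proposition~\ref{P:complex}, applied to the weights $(m,m,0)$. Hence $\omega=\bigotimes_{v\mid\infty}\omega_v$ is a basis of the line
\[
\Hom_{K_\infty}(\textstyle\bigwedge^r\mathfrak p\otimes L_k,\pi^D_\infty)=H^r(\mathfrak g,K_\infty;\pi_\infty^D\otimes L_k^\vee)
\]
(see \cite[II.3.1]{BoW} and \cite[\S3]{Har}).

For a neat open compact subgroup $K\subset G(\A_f)$, consider the oriented manifold
\[
Y(K)=G(F)\backslash\big(G(\A_f)/K\times(\mathbf H^3)^r\big),
\]
and put $H(k)=\varinjlim_KH^r_c(Y(K),L_k^\vee)$. Let $H[\pi]$ be its $\pi_f^D$-isotypic part, and let $\mathcal A(\pi^D)$ be the space of automorphic forms of $\pi^D$. We use the following standard facts \cite{Har,BorS,Clo,Hida}.
\begin{itemize}
\item The map $\varphi\mapsto[\varphi\circ\omega]$ is an isomorphism from $\Hom_{(\mathfrak g,K_\infty)}(\pi_\infty^D,\mathcal A(\pi^D))\simeq\pi_f^D$ onto $H[\pi]$. We write $\alpha\mapsto\varphi_\alpha$ for its inverse. When $Y(K)$ is not compact, rapidly decreasing forms compute $H_c^*$ and its products.
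\item Each $\sigma\in\Aut(\C)$ acts on the coefficients and induces a $\sigma$-linear, $G(\A_f)$-equivariant bijection $H[\pi]\to H[{}^\sigma\pi]$.
\end{itemize}
Two splittings of $D$ over $\C$ differ by a unique element of $\PGL_2(\C)$. So the action of $\sigma$ on the coefficients is canonical, and it preserves the invariant polynomials $\Delta$.

\subsection{Petersson periods}
Let $b$ be a non-zero $G(\A_f)$-invariant bilinear form on $H[\pi]$. Let $B$ also denote the product of the forms $B$ at the archimedean places. Define $\Omega(\pi,b)\in\C^\times$ by
\begin{equation}\label{E:period}
\int_{G(F)\backslash G(\A)}\varphi_\alpha(f)\,\varphi_{\alpha'}(f')\,dg
=\frac{L(1,\pi,\Ad)}{(2\pi)^{3r_1+4r}\,\Omega(\pi,b)}\;B(f,f')\,b(\alpha,\alpha').
\end{equation}
For $\sigma\in\Aut(\C)$, define ${}^\sigma b$ on $H[{}^\sigma\pi]$ by ${}^\sigma b(\sigma\alpha,\sigma\alpha')=\sigma(b(\alpha,\alpha'))$. We compare $\Omega(\pi,b)$ with $c(\pi;\xi,\xi')$ in Proposition~\ref{P:compare}.

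\section{The balanced $p$-adic $L$-function}\label{S:3}

\subsection{Trilinear periods}
Let $k_1,k_2,k_3$ be balanced weights, and write $\Delta$ for the tensor product over $\tau\in\Sigma$ of the invariant polynomials. For $\alpha_i\in H(k_i)$ put
\[
\cP(\alpha_1\otimes\alpha_2\otimes\alpha_3)=\vol(K)\int_{Y(K)}(\alpha_1\cup\alpha_2\cup\alpha_3)(\Delta),
\]
where $K$ is any sufficiently small level. The fundamental class is integral and $\vol(K)$ is rational, so
\begin{equation}\label{E:Psigma}
\sigma(\cP(\alpha))=\cP(\sigma\alpha)\qquad(\sigma\in\Aut(\C)).
\end{equation}

\subsection{Nearly ordinary families}\label{SS:fam}
In this subsection and the next, $D$ is split above $p$. Put $F_p=F\otimes\Q_p$, and identify $G(F_p)$ with $\PGL_2(F_p)$. Let $K_p$ be its standard maximal compact subgroup. Let $\cO$ be the ring of integers of a finite extension of $\Q_p$, and let $\bI$ be a complete Noetherian local $\cO$-algebra with finite residue field.

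For a continuous character $\mu\colon F_p^\times\to\bI^\times$, let $\mathcal C(\mu)$ be the $G(F_p)$-module of continuous functions $f\colon\prod_{v\mid p}(F_v^2\smallsetminus0)\to\bI$ with
\[
f(tx)=\mu(t)^2f(x),\qquad (gf)(x)=\mu(\det g)^{-1}f(xg).
\]
The module of measures $\mathcal D(\mu)=\Hom_\bI(\mathcal C(\mu),\bI)$ is a $G(F)$-module, so it defines a local system on each $Y(K)$.

\begin{defn}
A \emph{nearly ordinary family} over $\bI$ is a class $\bal\in H^r_c(Y(K^pK_p),\mathcal D(\mu))$, for some $\mu$ and some tame level $K^p$, whose image in $\varinjlim_KH_c^r(Y(K),\mathcal D(\mu))$ is fixed by $G(F_p)$.
\end{defn}

\begin{rem}
Hida's nearly ordinary eigenclasses of degree $r$ give such families. An eigenclass of Iwahori level has coefficients in the measures on a disc of $\bP^1(F_p)$. Choose $\mu$ according to its weight and its $U_v$-eigenvalues. The eigenvalue equations then say that the class is the sum of its translates to the maximal subdiscs. So the sum of its translates over a partition of $\bP^1(F_p)$ into discs does not depend on the partition, and is fixed by $G(F_p)$. For Hida theory over fields with complex places see \cite{HidaF}, and for classes over Bianchi families see \cite{BW}. Constant families, with $\bI=\cO$, are allowed.
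\end{rem}

Let $Q\colon\bI\to\overline\Q_p$ be a continuous $\cO$-algebra homomorphism such that
\[
\mu_Q(t)=\prod_{\tau\in\Sigma}\tau(t)^{k_\tau}\cdot\chi(t)^{-1}|t|^{-1/2}
\]
with $k\in\Z_{\ge0}^\Sigma$ and $\chi=(\chi_v)_{v\mid p}$ locally constant. Multiplication of functions is a $G(F_p)$-equivariant map $L_k\otimes I(\chi)\to\mathcal C(\mu_Q)\otimes\overline\Q_p$, where $I(\chi)=\bigotimes_{v\mid p}I(\chi_v)$. Let $f\in I(\chi)$. At any level fixing $f$, the rule
\[
(g,\nu)\longmapsto\big(g,\ P\mapsto\nu_Q(P\cdot g_pf)\big)\qquad(g\in G(\A_f),\ \nu\in\mathcal D(\mu))
\]
is a morphism of local systems $\mathcal D(\mu)\to L_k^\vee$. Let $\bal_Q(f)\in H(k)$ be the image of $\bal$. For $h\in G(F_p)$ we have $h\cdot\bal_Q(f)=(h\bal)_Q(hf)$. Hence
\[
\bal_Q\colon I(\chi)\longrightarrow H(k)
\]
is $G(F_p)$-equivariant.

We call $Q$ \emph{classical} if $\bal_Q$ is non-zero and has image in $H[\pi]$ for a cuspidal representation $\pi=\pi_Q$. Then $\pi_v$ is a quotient of $I(\chi_v)$ for each $v\mid p$. By the bound of Kim and Shahidi \cite{KS},
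\begin{equation}\label{E:adm}
\text{either }|\re\chi_v|<\tfrac16\text{ or }\chi_v\text{ is special.}
\end{equation}
Write $H[\pi]=\pi^p\otimes\pi_p$. Then $\bal_Q(f)=\alpha_Q^p\otimes f$ for a non-zero vector $\alpha_Q^p\in\pi^p$. Choose a non-zero invariant form $b^p$ on $\pi^p$, and put
\begin{equation}\label{E:bQ}
b_v=\frac{\zeta_v(2)}{L(1,\pi_v,\Ad)}\,B\quad(v\mid p),\qquad \Omega_Q=\Omega\Big(\pi,\ b^p\otimes\bigotimes_{v\mid p}b_v\Big).
\end{equation}
The choice of $b^p$ cancels between $\Omega_Q$ and $\sI^p(Q)$ in Theorem~\ref{T:B}.

\subsection{The construction of $\Theta$}
Let $\bal_i$ be families with characters $\mu_i$, viewed at a common neat level $K=K^pK_p$. For finite $v$, let $\cU_v^\circ$ be the set of triples of points of $\bP^1(F_v)$ with pairwise distinct reductions. Define an $\mathcal R$-valued function by
\[
\bDe(x_1,x_2,x_3)=\prod_{l=1}^3(\mu_i\mu_j\mu_l^{-1})(x_i\wedge x_j)
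\]
above $\prod_{v\mid p}\cU_v^\circ$, and by $\bDe=0$ elsewhere. It is continuous and homogeneous of degree $\mu_i^2$ in $x_i$. It is a $K_p$-invariant element of $\mathcal C(\mu_1)\widehat\otimes\mathcal C(\mu_2)\widehat\otimes\mathcal C(\mu_3)$. Therefore $(g,\nu)\mapsto\nu(g_p\bDe)$ is a morphism of local systems $\bigotimes_i\mathcal D(\mu_i)\to\mathcal R$ on $Y(K)$.

\begin{defn}
The $p$-adic $L$-function of $(\bal_1,\bal_2,\bal_3)$ is
\[
\Theta=\vol(K)\int_{Y(K)}(\bal_1\cup\bal_2\cup\bal_3)(\bDe)\in\vol(K)\cdot\mathcal R .
\]
\end{defn}

For a triple $\chi$ of characters of $F_v^\times$, define $f_v^\circ\in I(\chi_1)\otimes I(\chi_2)\otimes I(\chi_3)$ by
\begin{equation}\label{E:f0}
f_v^\circ=\mathbf 1_{\cU_v^\circ}\cdot|\delta|^{-1/2}\prod_{l=1}^3\eta_l(x_i\wedge x_j)^{-1}.
\end{equation}

\begin{prop}\label{P:spec}
Let $Q$ be a triple of classical points with balanced weights, and put $\alpha_Q^p=\bigotimes_i\alpha_{Q_i}^p$. Then
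\[
\Theta(Q)=\cP\Big(\alpha_Q^p\otimes\bigotimes_{v\mid p}f_v^\circ\Big).
\]
\end{prop}

\begin{proof}
The specialization of $\mu_i\mu_j\mu_l^{-1}$ at $Q$ is $t\mapsto\prod_\tau\tau(t)^{a_{l,\tau}}\cdot\eta_l(t)^{-1}|t|^{-1/2}$. Hence $\bDe$ specializes to $\Delta\cdot f^\circ$, where $f^\circ=\bigotimes_{v\mid p}f_v^\circ$. Write $f^\circ=\sum_nf_{1,n}\otimes f_{2,n}\otimes f_{3,n}$, and pass to a level fixing every $f_{i,n}$. Since $\Delta$ is invariant,
\[
\nu_Q(g_p\bDe_Q)=\sum_n\nu_Q\big(\Delta\cdot g_pf_{1,n}\otimes g_pf_{2,n}\otimes g_pf_{3,n}\big).
\]
By the functoriality of the cup product, $\Theta(Q)=\sum_n\cP\big(\bigotimes_i\bal_{i,Q_i}(f_{i,n})\big)$, as required.
\end{proof}

\subsection{Ichino's formula}
Let $\Pi$ be balanced, and suppose that each $\pi_i$ transfers to $G$. Choose invariant forms $b_i=\bigotimes_vb_{i,v}$ on $H[\pi_i]$. On $\Pi_v^D=\bigotimes_i\pi_{i,v}^D$ we use the form $b_v=\bigotimes_ib_{i,v}$ if $v$ is finite, and $b_v=B\otimes B\otimes B$ if $v$ is infinite. Put
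\[
J_v(\phi)=\int_{G(F_v)}b_v(g\phi,\phi)\,dg_v\qquad(\phi\in\Pi_v^D).
\]
This converges absolutely by \cite[Lemma 2.1]{Ich} and \cite{KS}. For finite $v$ put
\begin{equation}\label{E:Iv}
\sI_v(\phi)=\frac{\prod_iL(1,\pi_{i,v},\Ad)}{\zeta_v(2)^2L(\hf,\Pi_v)}\,J_v(\phi).
\end{equation}
For unramified data $\sI_v(\phi)=b_v(\phi,\phi)$. So $\sI=\bigotimes_{v\nmid\infty}\sI_v$ is a quadratic form on $\bigotimes_iH[\pi_i]$. The number $\sI^p(Q)$ in Theorem~\ref{T:B} is the value of $\bigotimes_{v\nmid p\infty}\sI_v$ at $\alpha_Q^p$.

Ichino's theorem \cite[Theorem 1.1]{Ich} is stated for the Tamagawa measure $c_D\,dg$. Rewritten for $dg$ and combined with \eqref{E:period}, it says that for $\alpha\in\bigotimes_iH[\pi_i]$ and $\phi=\bigotimes_{v\mid\infty}\phi_v$,
\begin{equation}\label{E:Ichino}
\Big(\int_{G(F)\backslash G(\A)}\varphi_\alpha(\phi)(g,g,g)\,dg\Big)^2
=\frac{c_D^2\zeta_F(2)^2}{8\,(2\pi)^{9r_1+12r}}\cdot\frac{L(\hf,\Pi)}{\prod_i\Omega(\pi_i,b_i)}\cdot\sI(\alpha)\prod_{v\mid\infty}J_v(\phi_v).
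\end{equation}

The cup product is represented by the exterior product of the forms $\varphi_{\alpha_i}\circ\omega$. Evaluate this product on an orthonormal frame and on $\Delta$. We find that $\pm\cP(\alpha)$ is the integral in \eqref{E:Ichino} for $\phi_v=\bw_v$, where $\bw_v=\Delta$ if $v$ is real, and
\begin{equation}\label{E:w}
\bw_v=(2\pi)^{-2a_0-1}\,\overline\Delta\cdot\Delta(\partial)W,\qquad
W=\sum_{w\in S_3}\sgn(w)\,u'_{w(1)}\otimes u'_{w(2)}\otimes u'_{w(3)},
\end{equation}
if $v$ is complex. Here $\Delta$ and $a_0$ are formed with the weights at $v$.

\section{Local integrals (I): the open orbit and the finite places}\label{S:4}

\subsection{The open orbit}
Let $v$ be finite or complex, and let $\cU$ be the set of triples of distinct points of $\bP^1(F_v)$. The group $\PGL_2(F_v)$ acts simply transitively on $\cU$. The invariant measure $|\delta|^{-1}dx_1dx_2dx_3$ therefore gives a Haar measure $d^*g$, and
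\begin{equation}\label{E:meas}
d^*g=\zeta_v(2)^{-1}dg_v\quad(v\text{ finite}),\qquad d^*g=16\pi^2\,dg_v\quad(v\text{ complex}).
\end{equation}
For finite $v$, this holds because $\cU_v^\circ$ is an orbit of $\PGL_2(\cO_{F_v})$ of volume $(q_v^3-q_v)q_v^{-3}$. For complex $v$, put $e^{t+\sqrt{-1}\theta}=(z_3-z_1)/(z_3-z_2)$. Then $d^*g=2\,d\theta\,dm$, where $dm=4|z_1-z_2|^{-2}dA_1dA_2\,dt$ is the Liouville measure on the unit tangent bundle of $\mathbf H^3$. The fibres of that bundle have area $4\pi$, which gives the constant $2\cdot2\pi\cdot4\pi$.

Let $\chi=(\chi_1,\chi_2,\chi_3)$, and write $I(\chi)=\bigotimes_iI(\chi_i)$. We keep the letters $M$ and $B$ for the tensor products of the three intertwining operators and of the three forms. Put
\[
\cK_\chi=|\delta|^{-1/2}\prod_{l=1}^3\eta_l(x_i\wedge x_j),\qquad
\ell_\chi(f)=\iiint f\,\cK_\chi\,dx_1dx_2dx_3\qquad(f\in I(\chi)).
\]
The integral converges absolutely where two points meet if $\re\eta_l>-\hf$ for $l=1,2,3$. It converges where all three meet if in addition $\re\eta_0>-\hf$.

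\begin{prop}\label{P:key}
Suppose that $|\re\chi_i|<\frac16$ for all $i$. Then for $f\in I(\chi)$,
\[
\int_{\PGL_2(F_v)}B(gf,f)\,d^*g=\bga(\chi)\,\ell_\chi(f)^2 .
\]
\end{prop}

\begin{proof}
The map $f\mapsto f\cK_\chi|\delta|$ is an equivariant map from $I(\chi)$ to $L^1(\cU)$, and $\ell_\chi(f)$ is the integral of the image. Since $\cK_\chi\cK_{\chi^{-1}}=|\delta|^{-1}$, these maps for $\chi$ and $\chi^{-1}$ carry $\langle\,,\rangle$ to the integration pairing on $\cU$. As $\cU$ is a principal homogeneous space, Fubini's theorem gives
\[
\int\langle gf,f'\rangle\,d^*g=\ell_\chi(f)\,\ell_{\chi^{-1}}(f')\qquad(f'\in I(\chi^{-1})).
\]
It remains to prove that $\ell_{\chi^{-1}}(Mf)=\bga(\chi)\ell_\chi(f)$.

All four characters $\eta_l$ take the same value $\epsilon$ at $-1$. Replacing $\chi_1$ by $\chi_1^{-1}$ replaces $(\eta_2,\eta_3)$ by $(\eta_3^{-1},\eta_2^{-1})$. We claim that
\[
\ell_{(\chi_1^{-1},\chi_2,\chi_3)}\circ(M\otimes1\otimes1)=\epsilon\,\gamma(\eta_2)\gamma(\eta_3)\,\ell_\chi .
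\]
It is enough to compare the integrals over $x_1$ for fixed $x_2\ne x_3$. By equivariance we may take $x_2=(1,0)$ and $x_3=(0,1)$. The claim is then Lemma~\ref{L:Tate} with $(\eta,\eta')=(\eta_2,\eta_3)$.

Now apply the claim to the second factor and then to the third. The two new constants are $\epsilon\gamma(\eta_2^{-1})\gamma(\eta_0)$ and $\epsilon\gamma(\eta_2)\gamma(\eta_1)$. Since $\gamma(\eta_2)\gamma(\eta_2^{-1})=\epsilon$, the product of the three constants is $\bga(\chi)$.
\end{proof}

\subsection{The places above $p$}
For $F_v=\Q_p$, the next result is, up to normalization, \cite[Proposition 5.6]{Hsi}.

\begin{prop}\label{P:p}
Let $v$ be finite, and suppose that each $\chi_i$ satisfies \eqref{E:adm}. Then
\[
\int_{\PGL_2(F_v)}B(gf_v^\circ,f_v^\circ)\,dg_v=\zeta_v(2)^{-1}\bga(\chi).
\]
\end{prop}

\begin{proof}
We have $f_v^\circ\cK_\chi|\delta|=\mathbf 1_{\cU_v^\circ}$, so $\ell_\chi(f_v^\circ)=\zeta_v(2)^{-1}$. If no $\chi_i$ is special, the result follows from Proposition~\ref{P:key} and \eqref{E:meas}.

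In general, replace $\chi_i$ by $\chi_{i,s}=\chi_i|\cdot|^{s_i}$. The values of $f_v^\circ$ on primitive vectors do not change. Let $\varpi$ be a uniformizer. Let $f,f'\in I(\chi_{i,s})$ be sections whose values on primitive vectors are fixed. For $n$ at least some $n_0$ depending only on their levels, the usual asymptotics of matrix coefficients give
\[
B(\operatorname{diag}(\varpi^n,1)f,f')=q_v^{-n/2}\big(A^+(s_i)\chi_{i,s}(\varpi)^n+A^-(s_i)\chi_{i,s}(\varpi)^{-n}\big).
\]
The functions $A^\pm$ are holomorphic where $\re\chi_{i,s}<\hf$ and $\chi_{i,s}(\varpi)^2\neq1$. If $\chi_i$ is special, then $A^+(0)=0$, because the Steinberg representation is square integrable.

Summing over the Cartan decomposition and continuing the formula already proved, we obtain an identity of meromorphic functions
\begin{equation}\label{E:cont}
\zeta_v(2)^{-1}\bga(\chi_s)=h(s)+\sum_{e\in\{\pm1\}^3}A^e(s)\frac{t_e(s)^{n_0}}{1-t_e(s)},\qquad
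t_e(s)=q_v^{-1/2}\prod_i\chi_{i,s}(\varpi)^{e_i}.
\end{equation}
Here $h$ is holomorphic. Each $A^e$ is a finite sum of products $A^{e_1}(s_1)A^{e_2}(s_2)A^{e_3}(s_3)$, so it vanishes along $s_i=0$ whenever $\chi_i$ is special and $e_i=1$.

Call $e$ \emph{bad} if $e_i=1$ for some special $\chi_i$. Suppose that $s$ is small and that $s_i=0$ for all special $\chi_i$. The integral then converges and is continuous in the other $s_i$. For generic values of these variables it is the right side of \eqref{E:cont} without the bad terms. We must show that the bad terms do not contribute in the limit.

Suppose first that one or two of the $\chi_i$ are special. For generic values of the other $s_i$ no $t_e(s)$ equals $1$, so the bad terms vanish. Let these $s_i$ tend to $0$. If two characters are special, all four $\gamma$-factors are regular at $s=0$. If only $\chi_1$ is special, only $\gamma(\eta_1)$ can have a pole, and it is then cancelled by a zero of $\gamma(\eta_0)$. Both of these characters are twisted by $|\cdot|^{s_2+s_3}$. In either case $\bga(\chi_s)$ tends to the value \eqref{E:gamma}.

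If all three characters are special, take $s_1=s_2=s_3\to0$. All four $\gamma$-factors are regular. We can have $t_e(0)=1$ only if exactly two of the $e_i$ equal $1$. Then $A^e$ has at least a double zero and $1-t_e$ has a simple zero, so the bad terms tend to $0$.
\end{proof}

\subsection{The remaining finite places}

\begin{lm}\label{L:rat}
Let $\sigma\in\Aut(\C)$, and use the forms ${}^\sigma b_i$ on $H[{}^\sigma\pi_i]$. Then $\sigma(\sI(\alpha))=\sI(\sigma\alpha)$.
\end{lm}

\begin{proof}
The local factors $L(\hf,\Pi_v)$ and $L(1,\pi_{i,v},\Ad)$ are $\Aut(\C)$-equivariant, because the local Langlands correspondence for $\GL_2$ is so after a twist by $|\cdot|^{1/2}$. If $G(F_v)$ is compact, $J_v(\phi)$ is a finite rational linear combination of values of $b_v$.

Otherwise let $c_n$ be the integral over the $n$-th Cartan double coset, which is such a combination. By the asymptotics of matrix coefficients, $\sum c_nt^n$ is a rational function. By absolute convergence it is regular at $t=1$, with value $J_v(\phi)$. The same holds for ${}^\sigma\Pi$, whose series is $\sum\sigma(c_n)t^n$. Hence $J_v(\sigma\phi)=\sigma(J_v(\phi))$.
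\end{proof}

\section{Local integrals (II): the archimedean places}\label{S:5}

Fix an infinite place $v$, and let $k_i$ and $a_l$ be the integers attached to $v$. Since $\sum_{l=0}^3(a_l+1)=2a_0+3$, we have
\begin{equation}\label{E:Gam}
\prod_{l=0}^3\Gamma_\C(a_l+1)=2^4(2\pi)^{-2a_0-3}\beta(0).
\end{equation}
The factor $L(\hf,\Pi_v)$ is this product if $v$ is real, and its square if $v$ is complex.

\subsection{The real places}

\begin{prop}\label{P:real}
If $v$ is real, then $J_v(\bw_v)=2^{-4}(2\pi)^5L(\hf,\Pi_v)$.
\end{prop}

\begin{proof}
The vector $\bw_v=\Delta$ is invariant. By Lemma~\ref{L:Cayley}, $J_v(\bw_v)=B(\Delta,\Delta)=(2\pi)^{2-2a_0}\beta(0)$. Now use \eqref{E:Gam}.
\end{proof}

\subsection{The complex places}
We begin with weight zero. Let $\ell_0$ be the form $\ell_\chi$ for $\chi=(\lambda_0,\lambda_0,\lambda_0)$. Its kernel is $\cK_\chi=\bar\delta^{-1}$.

\begin{lm}\label{L:base}
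We have $\ell_0(W)=4\sqrt{-1}\,(2\pi)^3$.
\end{lm}

\begin{proof}
For smooth functions $u,w$ on $\bP^1(\C)$ put
\[
A(u,w)(x_3)=\iint u'(x_1)\,w'(x_2)\,\bar\delta^{-1}\,dx_1dx_2 .
\]
If $x_1=(1,z_1)$, $x_2=(1,z_2)$ and $x_3=(0,1)$, then $\delta=z_1-z_2$. The Cauchy--Pompeiu formula reads
\[
\int_\C\frac{\partial u}{\partial z}(z_1)\frac{dA(z_1)}{\bar z_1-\bar z_2}=-\pi\big(u(z_2)-u(\infty)\big).
\]
Since $dz=2\,dA$, it gives
\begin{equation}\label{E:A}
A(u,w)(0,1)=-4\pi\int_\C\big(u-u(\infty)\big)\frac{\partial w}{\partial z}\,dA .
\end{equation}

Put $u_\pm=u_1\pm\sqrt{-1}\,u_2$ and $\rho=1+z\bar z$. Then
\[
\frac{\partial u_+}{\partial z}=\frac2{\rho^2},\qquad
\frac{\partial u_-}{\partial z}=-\frac{2\bar z^2}{\rho^2},\qquad
\frac{\partial u_3}{\partial z}=-\frac{2\bar z}{\rho^2}.
\]
As $u'(0,1)=\lim_{z\to\infty}z^2\,\partial u/\partial z$, we get $u_+'(0,1)=u_3'(0,1)=0$ and $u_-'(0,1)=-2$. We also have $u_3-u_3(\infty)=2/\rho$ and $u_+(\infty)=0$. Both $\int\rho^{-3}dA$ and $\int z\bar z\rho^{-3}dA$ equal $\pi/2$, so \eqref{E:A} yields
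\[
A(u_3,u_+)(0,1)=-8\pi^2,\qquad A(u_+,u_3)(0,1)=8\pi^2 .
\]

Let $S(x_3)$ be the alternating sum of $A(u_+,u_-)(x_3)\,u_3'(x_3)$ over the six orderings of $(u_+,u_-,u_3)$. Only the two terms ending in $u_-'$ survive at $(0,1)$, and
\[
S(0,1)=-2\,(-8\pi^2-8\pi^2)=32\pi^2 .
\]
The group $\mathrm{SU}(2)$ acts on the span of the $u_n$ with determinant one, so it fixes $S$. Thus $S(x)=32\pi^2(X\bar X+Y\bar Y)^{-2}$ and $\int S\,dx=64\pi^3$. Finally $u_+\wedge u_-=-2\sqrt{-1}\,u_1\wedge u_2$, so $-2\sqrt{-1}\,\ell_0(W)=64\pi^3$.
\end{proof}

\begin{prop}\label{P:complex}
If $v$ is complex, then $J_v(\bw_v)=2^{-6}(2\pi)^8L(\hf,\Pi_v)$. In particular $J_v(\bw_v)\ne0$.
\end{prop}

\begin{proof}
Let $\ell_{k,s}$ and $\ell_{0,s}$ be the forms attached to the triples $(\lambda_{k_i}|\cdot|^s)_i$ and $(\lambda_0|\cdot|^s)_i$. For the first triple we have $\eta_l=\lambda_{a_l}|\cdot|^s$ for $l=1,2,3$. So the two kernels are
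\[
\Delta\,\overline\Delta^{-1}\bar\delta^{-1}|\delta|^s\qquad\text{and}\qquad\bar\delta^{-1}|\delta|^s .
\]
Put $W_s=W\prod_i(X_i\bar X_i+Y_i\bar Y_i)^{-2s}$.

If $h$ is a $C^1$ function on $\C^2\smallsetminus0$ with $h(tx)=t^{-1}\bar t^{-2}h(x)$, then $\int\partial_Yh\,dx=0$ by Stokes' theorem. By $\SL_2(\C)$-invariance, also $\int\partial_Xh\,dx=0$. So for $\re s$ large we may integrate by parts. The operator $\Delta(\partial)$ is holomorphic and has even order in each $x_i$. Hence Lemma~\ref{L:Cayley} gives
\[
\ell_{k,s}\big(\overline\Delta\cdot\Delta(\partial)W_s\big)
=\iiint W_s\cdot\Delta(\partial)\big(\Delta\,\bar\delta^{-1}|\delta|^s\big)\,dx_1dx_2dx_3
=\beta(s)\,\ell_{0,s}(W_s).
\]
The outer terms are holomorphic for $\re s>-\frac16$, so they agree at $s=0$. By \eqref{E:w} and Lemma~\ref{L:base},
\[
\ell_{k,0}(\bw_v)=4\sqrt{-1}\,(2\pi)^{2-2a_0}\beta(0).
\]

At $s=0$ we have $\eta_l=\lambda_{a_l}$ for all four $l$, and $\gamma(\lambda_m)=(\sqrt{-1})^{2m+1}$. Since $\sum_{l=0}^3a_l=2a_0-1$ is odd, $\bga(\chi)=-1$. Proposition~\ref{P:key} and \eqref{E:meas} now give
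\[
J_v(\bw_v)=\frac{16\,(2\pi)^{4-4a_0}\beta(0)^2}{16\pi^2}=4\,(2\pi)^{2-4a_0}\beta(0)^2 .
\]
By \eqref{E:Gam} we have $L(\hf,\Pi_v)=2^8(2\pi)^{-4a_0-6}\beta(0)^2$, and the result follows.
\end{proof}

\section{The central value formula and the interpolation}\label{S:6}

\subsection{Proofs of the main theorems}

\begin{thm}\label{T:cup}
Let $\Pi$ be balanced, and suppose that each $\pi_i$ transfers to $G$. Then for every $\alpha\in H[\pi_1]\otimes H[\pi_2]\otimes H[\pi_3]$,
\[
\cP(\alpha)^2=C_D\cdot\frac{\Lambda(\hf,\Pi)}{\prod_{i=1}^3\Omega(\pi_i,b_i)}\cdot\sI(\alpha).
\]
\end{thm}

\begin{proof}
Insert Propositions \ref{P:real} and \ref{P:complex} into \eqref{E:Ichino}. The resulting constant is
\[
\frac{c_D^2\zeta_F(2)^2}{8\,(2\pi)^{9r_1+12r}}\,\big(2^{-4}(2\pi)^5\big)^{r_1}\big(2^{-6}(2\pi)^8\big)^{r}.
\]
By \eqref{E:cD} this is the number $C_D$ of \eqref{E:CD}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:B}]
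By Proposition~\ref{P:spec} and Theorem~\ref{T:cup}, it suffices to compute $\sI_v(f_v^\circ)$ for $v\mid p$, using the forms \eqref{E:bQ}. The adjoint factors in \eqref{E:bQ} and \eqref{E:Iv} cancel. So Proposition~\ref{P:p} gives
\[
\sI_v(f_v^\circ)=\frac{\zeta_v(2)^3}{\zeta_v(2)^2L(\hf,\Pi_v)}\cdot\frac{\bga(\chi)}{\zeta_v(2)}=\mathcal E_v(\Pi_Q).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:A}]
Suppose that $L(\hf,\Pi)\ne0$. By the theorem of Harris and Kudla \cite{HK04}, there is a quaternion algebra $D$ such that $\Pi$ transfers to $D$ and the trilinear period is non-zero on $\Pi^D$. Three discrete series of $\PGL_2(\R)$ with balanced weights carry no non-zero invariant trilinear form \cite[\S9]{Pra}. So $D$ is ramified at all real places.

By \eqref{E:Ichino} there is an $\alpha$ with $\sI(\alpha)\neq0$. Apply Theorem~\ref{T:cup} to $\alpha$ and to $\sigma\alpha$. By \eqref{E:Psigma} and Lemma~\ref{L:rat},
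\[
\sigma\left(\frac{\Lambda(\hf,\Pi)}{\prod_i\Omega(\pi_i,b_i)}\right)=\frac{\Lambda(\hf,{}^\sigma\Pi)}{\prod_i\Omega({}^\sigma\pi_i,{}^\sigma b_i)} .
\]
In particular $L(\hf,{}^\sigma\Pi)\ne0$. Applying this also to ${}^\sigma\Pi$ and $\sigma^{-1}$ proves (1). Part (2) follows from the displayed identity and Proposition~\ref{P:compare} below. The quotient in (2) has finitely many conjugates, so it is algebraic.
\end{proof}

\subsection{The comparison of periods}
The following proposition is a form of the cohomological Waldspurger formula of \cite{Mol,GM}. We include a proof because we need it with the normalization \eqref{E:omega}.

\begin{prop}\label{P:compare}
Let $\pi$ have weight $k$ and transfer to $G$. Then $\pi$ has an admissible pair. For every admissible pair $(\xi,\xi')$ and every $\sigma\in\Aut(\C)$,
\[
\sigma\left(\frac{c(\pi;\xi,\xi')}{\Omega(\pi,b)}\right)=\frac{c({}^\sigma\pi;{}^\sigma\xi,{}^\sigma\xi')}{\Omega({}^\sigma\pi,{}^\sigma b)} .
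\]
\end{prop}

\begin{proof}
\emph{Step 1: reduction to one pair.} By \cite[Theorem I]{Hida} (see also \cite[Theorem 1.1]{Rag}), there are periods $\Omega^\epsilon(\pi)$ such that
\[
\Lambda(\hf,\pi\otimes\xi)\big/\mathfrak g(\xi)\,\Omega^\epsilon(\pi)
\]
is $\Aut(\C)$-equivariant for all $\xi$ of finite order and signature $\epsilon$. Here $\mathfrak g(\xi)$ is the Gauss sum. The quotient $\mathfrak g(\xi)\mathfrak g(\xi')/\mathfrak g(\vartheta)$ is equivariant. Moreover $\mathfrak g(\vartheta)$ is a rational multiple of $N_\vartheta^{1/2}$ times a constant depending only on $F$. So for each signature it suffices to treat one admissible pair.

\emph{Step 2: the choice of a pair and a torus.} Suppose that $D=\mathrm M_2(F)$, so that $F$ is totally imaginary. By Rohrlich's theorem \cite{Roh} there is a $\xi$ with $L(\hf,\pi\otimes\xi)\ne0$. By the functional equation, $(\xi,\xi^{-1})$ is admissible. Let $T$ be the diagonal torus, and let $\varrho=\xi$.

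Suppose that $D$ is a division algebra. For $\xi^2=1$ put $e_v(\xi)=\varepsilon(\hf,\pi_v\otimes\xi_v)\xi_v(-1)$. This sign is independent of $\xi_v$ if $\pi_v$ is a principal series, and takes both values if $\pi_v$ is a discrete series \cite{Wal91}. At a real place it changes with the parity of $\xi_v$. If $\prod_ve_v(\xi_0)=1$, then there is a quadratic $\xi$ with $L(\hf,\pi\otimes\xi)\ne0$ which agrees with $\xi_0$ at any given finite set of places \cite[Theorem B]{FH}.

Since $\pi$ has a discrete series component, we can choose a quadratic $\xi$ with $L(\hf,\pi\otimes\xi)\neq0$. If $F$ has a real place and an admissible pair is given, we keep its $\xi$. Since $D$ is ramified at an even number of places, we can then choose a quadratic $\xi'$ with $L(\hf,\pi\otimes\xi')\ne0$ such that $e_v(\xi)e_v(\xi')=-1$ exactly at those places. The pair $(\xi,\xi')$ is admissible, and the quadratic extension $F'$ cut out by $\vartheta$ embeds in $D$. Let $T=F'^\times/F^\times$ and $\varrho=\xi\circ\mathrm N_{F'/F}$.

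In both cases $\varrho$ is trivial at infinity. By the theorem of Tunnell and Saito \cite{Tun,Sai}, $\pi_v^D\otimes\varrho_v$ has a non-zero $T(F_v)$-invariant form for every $v$.

\emph{Step 3: Waldspurger's formula.} Give the maximal compact subgroup of $T(F_v)$ volume one at finite and real places. At a complex place, choose the splitting of $D$ so that $T$ is diagonal. Use there the product of arc length on the axis of $T$ and the probability measure on the circle. This measure is $(4\pi)^{-1}dz/|z|$. The Tamagawa measure of $T$ is then a rational multiple of
\[
(2\pi)^{r_1+r}(|d_F|N_\vartheta)^{-1/2}L(1,\vartheta)^{-1}\,dt,
\]
where the residue replaces $L(1,\vartheta)$ if $\vartheta=1$. For finite $v$ put
\[
\mathscr W_v(\phi,\phi')=\frac{L(1,\vartheta_v)L(1,\pi_v,\Ad)}{\zeta_v(2)L(\hf,\pi_v\otimes\xi_v)L(\hf,\pi_v\otimes\xi'_v)}\int_{T(F_v)}b_v(t\phi,\phi')\varrho_v(t)\,dt .
\]
By Step 2 and \cite{Wal85}, the form $\mathscr W=\bigotimes_v\mathscr W_v$ on $H[\pi]$ is non-zero. It is $\Aut(\C)$-equivariant by the proof of Lemma~\ref{L:rat}.

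Write $P(\varphi,\varrho)=\int_{T(F)\backslash T(\A)}\varphi\varrho\,dt$. We use Waldspurger's formula \cite[Proposition 7]{Wal85}, which for split $T$ is Hecke's integral combined with the formula for the Petersson product. With \eqref{E:cD} and \eqref{E:period}, it reads
\begin{multline}\label{E:Wal}
P(\varphi_\alpha(f),\varrho)\,P(\varphi_{\alpha'}(f),\varrho^{-1})\\
=\frac{w\,N_\vartheta^{1/2}}{(2\pi)^{2r_1+3r}}\cdot\frac{L(\hf,\pi\otimes\xi)L(\hf,\pi\otimes\xi')}{\Omega(\pi,b)}\,\mathscr W(\alpha,\alpha')\prod_{v\mid\infty}\int_{T(F_v)}B(tf_v,f_v)\,dt,
\end{multline}
where $f=\bigotimes_{v\mid\infty}f_v$, and $w\in\Q^\times$ depends only on $D$ and $T$.

\emph{Step 4: the toric cycle.} Let $\mathbf j\in D^\times$ have trace zero and commute with $T$, and let $d=\mathbf j^2\in F^\times$. At an embedding $\tau$, the polynomial $\mathbf q_\tau(x)=x\wedge x\mathbf j$ is $T$-invariant. It equals $\pm2\sqrt{\tau(d)}\,XY$ when $T$ is diagonal. Put $\mathbf q^k=\bigotimes_\tau\mathbf q_\tau^{k_\tau}$.

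For a small open compact subgroup $U\subset T(\A_f)$, the oriented $r$-manifold $T(F)\backslash(T(\A_f)/U\times\R^r)$ maps properly to $Y(K)$. Let $\cP_T(\alpha,\varrho)$ be $\vol(U)$ times the integral of $\varrho\cdot\alpha(\mathbf q^k)$ over it. Then $\sigma(\cP_T(\alpha,\varrho))=\cP_T(\sigma\alpha,{}^\sigma\varrho)$. On the other hand $\cP_T(\alpha,\varrho)=\pm P(\varphi_\alpha(f),\varrho)$, with a sign that depends only on the orientations. Here, writing $m=k_v$, we take $f_v=\mathbf q_v^m$ at real places and $f_v=\omega_v(e_3\otimes\mathbf q_v^m\otimes\overline{\mathbf q}_v^{\,m})$ at complex places.

At a real place, the integral in \eqref{E:Wal} is
\[
B(\mathbf q_v^m,\mathbf q_v^m)=(-4\tau(d))^m(2\pi)^{-2m}(m!)^2=(-4\tau(d))^m\cdot\tfrac14(2\pi)^2\,\Gamma_\C(m+1)^2 .
\]

At a complex place, first replace $\mathbf q_v$ by $XY$, and put $Z=Z(f_v;\lambda_m,\lambda_m)$. Fubini's theorem on the open orbit of $T$ in $\bP^1$, followed by Lemma~\ref{L:Tate}, shows that the integral is
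\[
(4\pi)^{-1}\lambda_m(-1)\gamma(\lambda_m)^2Z^2=(4\pi)^{-1}Z^2 .
\]
The kernel defining $Z$ is $(XY)^m(\overline{XY})^{-m-1}$, and $(\partial_X\partial_Y)^m(XY)^m=(m!)^2$. Integrating by parts as in Proposition~\ref{P:complex}, we get
\[
Z=\pm(2\pi)^{-2m-1}(m!)^2\int_\C\frac{\partial u_3}{\partial z}\,\frac{dz}{\bar z}=\mp2\,(2\pi)^{-2m}(m!)^2 .
\]
Restoring $\mathbf q_v$, we find that the integral is $(-4\tau(d))^m(-4\bar\tau(d))^m\cdot\frac18(2\pi)^3\,\Gamma_\C(m+1)^4$.

The powers of $2\pi$ in \eqref{E:Wal} now cancel, and we obtain
\[
\cP_T(\alpha,\varrho)\,\cP_T(\alpha',\varrho^{-1})=\frac{w}{4^{r_1}8^{r}}\prod_{\tau\in\Sigma}(-4\tau(d))^{k_\tau}\cdot\frac{c(\pi;\xi,\xi')}{\Omega(\pi,b)}\cdot\mathscr W(\alpha,\alpha').
\]
The same identity holds for ${}^\sigma\pi$, with the same torus. Every factor other than $c(\pi;\xi,\xi')/\Omega(\pi,b)$ is equivariant. Choosing $\alpha,\alpha'$ with $\mathscr W(\alpha,\alpha')\ne0$ completes the proof.
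\end{proof}

\section{Applications}\label{S:7}

\subsection{Elliptic curves over imaginary quadratic fields}
Let $F$ be imaginary quadratic. Let $E_1,E_2,E_3$ be elliptic curves over $F$ which correspond to cuspidal representations. A proof of the modularity of all elliptic curves over such fields is announced in \cite{OAI}.

\begin{cor}
If $L(E_i,1)\ne0$ for $i=1,2,3$, then
\[
\frac{\pi^2\,L(E_1\times E_2\times E_3,2)}{L(E_1,1)^2L(E_2,1)^2L(E_3,1)^2}\in\Q .
\]
In general, $L(E_i,1)^2$ may be replaced by any non-zero value $L(E_i,\xi_i,1)L(E_i,\xi_i^{-1},1)$ with $\xi_i$ of finite order. The quotient then lies in $\Q(\xi_1,\xi_2,\xi_3)$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{T:A} with $k_i=0$ and ${}^\sigma\pi_i=\pi_i$. The archimedean factors are $2^8(2\pi)^{-10}$ in the numerator and $2^{12}(2\pi)^{-12}$ in the denominator.
\end{proof}

\subsection{Cup products on arithmetic $3$-manifolds}
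When $r=1$, the $Y(K)$ are congruence arithmetic hyperbolic $3$-manifolds. In weight zero, $\cP$ is then their triple intersection form, up to the factor $\vol(K)$.

\begin{cor}\label{C:cup}
Let $\Pi$ be balanced and transfer to $G$. The form $\cP$ is non-zero on $H[\pi_1]\otimes H[\pi_2]\otimes H[\pi_3]$ if and only if $L(\hf,\Pi)\ne0$ and $\Pi_v^D$ has a non-zero invariant form for every finite $v$.
\end{cor}

\begin{proof}
The conditions are necessary by Theorem~\ref{T:cup}. Suppose that they hold. By Prasad's dichotomy \cite{Pra}, $D$ is the algebra found in the proof of Theorem~\ref{T:A}. So $\sI\ne0$, and Theorem~\ref{T:cup} gives $\cP\neq0$.
\end{proof}

\subsection{Non-vanishing in families}

\begin{cor}
In Theorem~\ref{T:B}, suppose that $\bI_1=\bI_2=\cO$ and that $\bI_3$ is a domain of dimension two. Suppose that there is a balanced triple $Q^\circ$ of classical points such that $\Pi_{Q^\circ}$ satisfies the conditions of Corollary~\ref{C:cup} and has no special component above $p$. Then $L(\hf,\Pi_Q)\ne0$ for all but finitely many balanced triples $Q$ of classical points.
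\end{cor}

\begin{proof}
At $Q^\circ$ we have $|\re\eta_l|<\hf$ for all $l$, so the factors $\mathcal E_v$ are non-zero. By Theorem~\ref{T:cup} and Corollary~\ref{C:cup}, the quadratic form $\bigotimes_{v\nmid p\infty}\sI_v$ is the square of a non-zero linear form. The translates of $\alpha^p_{Q_i^\circ}$ under $G(\A_f^p)$ span $\pi^p_{Q_i^\circ}$. After replacing each $\bal_i$ by a translate, we may therefore assume that $\sI^p(Q^\circ)\ne0$. This does not change the classical points.

Now $\Theta(Q^\circ)\ne0$, so $\Theta$ is a non-zero element of $\bI_3[1/p]$ and has finitely many zeros. By Theorem~\ref{T:B}, $L(\hf,\Pi_Q)=0$ implies $\Theta(Q)=0$.
\end{proof}

\end{document}
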